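\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{define}{Definition}
\newtheorem{question}{Question}

\newcommand{\T}{{\mathbb T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\id}{{\rm id}}
\newcommand{\eps}{\epsilon}

\title[Almost nowhere $C^1$ invariant Lagrangian graphs]{Almost nowhere $C^1$ invariant Lagrangian graphs for smooth Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every closed manifold of dimension at least three, we construct a $C^\infty$ Tonelli Hamiltonian with an invariant Lipschitz Lagrangian graph whose $C^1$ points lie in a closed set of measure zero. Thus Arnaud's regularity theorem for invariant curves of twist maps does not extend to higher dimension.
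\end{abstract}

\maketitle

Let $M$ be a closed connected manifold of dimension $n$. A Hamiltonian on $T^*M$ is called {\it Tonelli} if it is superlinear and has positive definite Hessian on every fiber. Such Hamiltonians are the higher dimensional counterpart of twist maps. The role of essential invariant curves is played by {\it invariant Lagrangian graphs}, that is, graphs of continuous closed $1$-forms that are preserved by the flow.

Birkhoff's theorem that invariant curves are Lipschitz remains true in this setting \cite{herman89,fathi}. We will use it in the following form, due to Fathi \cite{fathi}: {\it if $H$ is a smooth Tonelli Hamiltonian and $u\in C^1(M)$ solves $H(x,du)=0$, then $du$ is Lipschitz and its graph is invariant by the flow of $H$.}

A Lipschitz graph $\Gamma$ is {\it $C^1$ at a point} if all the limits of secants through two points of $\Gamma$ that tend to this point lie in a single $n$-plane. Equivalently, the $1$-form is strictly differentiable there. The set of such points is preserved by every diffeomorphism that preserves $\Gamma$. By Rademacher's theorem a Lipschitz graph is differentiable almost everywhere, but it need not be $C^1$ anywhere.

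M.-C. Arnaud discovered that invariance forces more regularity. An essential invariant curve of a symplectic twist map of the annulus is $C^1$ on a dense $G_\delta$ set of full measure \cite{arnaud09}. The same holds for invariant Lagrangian graphs of Tonelli flows with non-degenerate rest points, when $M$ is a surface \cite{arnaud08}. In higher dimension she obtained regularity under additional dynamical assumptions, for instance when the flow on the graph is bi-Lipschitz conjugate to a linear flow. See \cite{arnaudICM} for a survey.

The exceptional set in these theorems can be non-empty for irrational curves. Arnaud \cite{arnaud14} constructed a $C^2$ twist map with a non-differentiable Denjoy curve. Avila and Fayad \cite{AF} constructed a $C^1$ twist map with a non-differentiable curve carrying minimal dynamics. Recently L. Wang \cite{wang1,wang2} obtained non-differentiable irrational curves for $C^\infty$ twist maps, and, for $C^r$ maps, sets of non-differentiability of Hausdorff dimension $2/(r+1)$. In all these examples, and in their products, the graph is $C^1$ on a residual set of full measure. As far as we know, the following problem left by Arnaud's work has remained open.

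\begin{question}
In higher dimension, is an invariant Lagrangian graph necessarily $C^1$ on a set of full measure, or at least on a dense set?
\end{question}

We show that the answer is negative on both counts, in the $C^\infty$ category.

\begin{theo}\label{main}
Let $M$ be a closed Riemannian manifold of dimension $n\geq 3$. There exist a vector field $X$ and a function $V$, both arbitrarily small in the $C^\infty$ topology, such that the flow of
$$H(x,p)=\tfrac12|p|^2+p(X)-V(x)$$
has an invariant Lipschitz Lagrangian graph that is $C^1$ at no point above an open dense subset of $M$ of full measure.
\end{theo}

\begin{coro}\label{cor}
An invariant graph with the same property exists
\begin{itemize}
\item for some $C^\infty$ symplectic twist map of $\T^n\times\R^n$, $n\geq3$, arbitrarily $C^\infty$ close to $(x,p)\mapsto(x+p,p)$;
\item in the unit cotangent bundle, for the geodesic flow of some $C^\infty$ metric on $\T^n$, $n\geq4$, arbitrarily $C^\infty$ close to the flat one.
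\end{itemize}
\end{coro}

The flows of Theorem \ref{main} have degenerate rest points, while the geodesic flows of Corollary \ref{cor} have no rest points. We do not treat twist maps of $\T^2\times\R^2$ or real analytic systems, and the dynamics on our graphs is not transitive.

\medskip

Following Herman \cite{herman83}, Avila and Fayad look for a rough circle map $f$ such that $f+f^{-1}$ is regular. With Hamiltonians of Ma\~n\'e's type \cite{mane}, the corresponding task is to find a rough function $u$ such that $\frac12|du|^2+du(X)$ is regular. We will do this locally.

Let $N=S^2\times\T^{n-3}$. It embeds in $\R^n$ as a hypersurface, so every open subset of $M$ contains smoothly embedded copies of $N\times[-1,1]$.

\begin{theo}\label{local}
Let $\cU\subset M$ be the interior of an embedded copy of $N\times[-1,1]$. There exist a $C^\infty$ vector field $X$, a $C^\infty$ function $V$ and a $C^1$ function $u$ on $M$, such that $X,V,u,du$ vanish outside $\cU$,
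\begin{equation}\label{HJ}
\tfrac12|du|^2+du(X)=V,
\end{equation}
and the graph of $du$ is $C^1$ at no point above an open subset of $\cU$ of full measure.
\end{theo}

\begin{proof}[Proof of Theorem \ref{main}]
Half of the measure of any open set can be filled by finitely many disjoint, small, almost Euclidean balls. In each of them we place a rescaled copy of a fixed embedding of $N\times[-1,1]$, and we repeat the procedure in the complement. This gives disjoint sets $\cU_j$ as in Theorem \ref{local} whose union has full measure.

Let $(X_j,V_j,u_j)$ be the corresponding solutions. For $c_j>0$ decreasing fast enough, the sums $X=\sum c_jX_j$ and $V=\sum c_j^2V_j$ converge and are small in $C^\infty$, and $u=\sum c_ju_j$ converges and is small in $C^1$. They satisfy \eqref{HJ} because the $\cU_j$ are disjoint. By Fathi's theorem the graph of $du$ is Lipschitz and invariant. Finally, an open set of full measure is dense.
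\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{main} to a flat torus, with $|du|<1$. Multiply $p(X)-V$ by a compactly supported function of $p$ that equals $1$ for $|p|\leq1$. The time one map still preserves the graph. It is a small compactly supported perturbation of $(x,p)\mapsto(x+p,p)$, hence a twist map.

For the second statement, add a circle variable $x_0$ with momentum $p_0$, and consider the dual metric
$$G=|p|^2+2p_0\,p(X)+(1-2V)p_0^2 .$$
The momentum $p_0$ is conserved, and $G=2H+1$ on $\{p_0=1\}$. So the graph of $dx_0+du$ is invariant and lies in $\{G=1\}$.
\end{proof}

Our proof of Theorem \ref{local} rests on the main idea of \cite{AF}. At a point where $\sum_{j\geq0}|Df^j|^{-2}$ is bounded, an invariant curve can be tilted by a definite amount on a tiny interval. The tilt is carried along a long piece of orbit and is removed where the interval has been stretched, at a small cost. Cutting off on stretched intervals is also what gives smoothness in \cite{wang2}. On the circle, the points where this sum is finite have measure zero. In higher dimension a Plykin type map \cite{plykin} stretches one direction on a whole open set. The new difficulties are to control the other directions and to restore this structure exactly after each tilt. For this we use two maps.

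\begin{define}\label{pair}
{\it Let $S^*$ be the complement of a finite set in $S^2$, with an atlas of smooth charts $(a,b)$ whose transitions are of the form $\pm\id+{\rm const}$. We call leaves the curves along which $a$ is locally constant. Two diffeomorphisms $P,Q$ of $S^2$, isotopic to the identity and preserving $S^*$, form a stretching pair if there are $\mu>1$ and a common fixed point $q\in S^*$ such that:
\begin{itemize}
\item[(i)] $P^*da=\pm\mu\,da$ and $Q^*da=\pm\mu\,da$, and every compact subset of $S^*$ lies in a compact subset of $S^*$ that both maps send into itself;
\item[(ii)] the leaf $\cL$ through $q$ is dense, and the iterates by $P$ of any compact arc of $\cL$ shrink to $q$ within $\cL$;
\item[(iii)] for some $r>0$, in a chart centered at $q$, $Q(a,b)=(\mu a,b)$ whenever $|a|,|b|\leq r$.
\end{itemize}}
\end{define}

Such a pair is constructed at the end of the paper. We let $P$ and $Q$ act on the first factor of $N$, and we put $N^*=S^*\times\T^{n-3}$. Choose smooth time dependent vector fields $Y^P_\tau$ and $Y^Q_\tau$ on $S^2$, $\tau\in[0,1]$, that vanish for $\tau$ near $0$ and $1$ and whose time one maps are $P$ and $Q$. Extend them periodically to $\tau\geq0$, and to negative times by $Y_{-\tau}=-Y_\tau$.

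We identify $\cU$ with $N\times\R$ by $\tau=\tan(\pi z/2)$, $z\in(-1,1)$. In the variables $(x,\tau)\in N\times\R$, the coefficients of the dual metric and all their derivatives grow at most polynomially in $\tau$. Moreover, the $C^k(M)$ norm of a function or of a vector field is controlled by its derivatives of order at most $k$ in $(x,\tau)$, weighted by a power of $1+|\tau|$. Put
$$h_0(\tau)=\exp\big(-(1+\tau^2)^{1/4}\big),\qquad e(\tau)=\mu^{-|\tau|}\exp\big(2\sqrt{|\tau|}\big).$$
The function $e$ is bounded and integrable. Since $h_0$ decays faster than any power, the vector field
$$Z_0=h_0(\tau)\,(\partial_\tau+Y^P_\tau)$$
extends by zero to a $C^\infty$ field on $M$.

\begin{define}
{\it Let $Z$ be a smooth vector field on $N\times\R$ with $h:=d\tau(Z)>0$, and let $\Phi_\tau:N\to N$ be its holonomy from the slice $N\times\{0\}$ to the slice $N\times\{\tau\}$. We call $Z$ admissible if there is an integer $T\geq0$ such that $Z=Z_0$ for $|\tau|\geq T$, and each of $\Phi_T$ and $\Phi_{-T}$ is a composition of $T$ maps taken from $\{P,Q\}$.}
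\end{define}

The field $Z_0$ is admissible. Given an admissible $Z$ and $x\in N^*$, extend the coordinate $a$ from a neighborhood of $(x,0)$ in the slice to a first integral $\hat a$ of $Z$. Integrating along the orbit of $(x,0)$, we define
$$R^+(x)=\int_0^{\infty}\frac{|d\hat a|^2}{h}\,d\tau,\qquad R^-(x)=\int_{-\infty}^0\frac{|d\hat a|^2}{h}\,d\tau,$$
$$\Delta(x)=\frac1{R^+(x)}+\frac1{R^-(x)}.$$
The integrals $R^\pm$ replace the sums $\sum|Df^j|^{-2}$ of \cite{AF}. The quantity $\Delta$ measures the gap between the Green bundles, although we will not use this fact.

On the slices $\tau=\pm j$, for integers $j\geq T$, we have $d\hat a=\pm\mu^{-j}da$. The isotopies between integer times have bounded distortion. So by (i), along the orbits issued from a compact set $K\subset N^*$,
\begin{equation}\label{tail}
|d\hat a|^2/h\leq C_K\,\mu^{-|\tau|}e(\tau)\qquad\text{for }|\tau|\geq T,
\end{equation}
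where $C_K$ does not depend on $Z$. In particular $R^\pm$ and $\Delta$ are positive continuous functions on $N^*$.

By a {\it segment} we mean a segment of the slice $N^*\times\{0\}$ along which only $a$ varies. The {\it slope} of a $C^1$ function $u$ on a segment is the difference quotient of $\partial_au$ between its endpoints. Theorem \ref{local} will be obtained by iterating the following lemma, in which norms are taken on $M$.

\begin{lemma}\label{step}
Let $Z$ be admissible, $x\in N^*$, $K\subset N^*$ compact, $k\in\N$ and $\eps>0$. There exist a smooth function $v$ and a smooth vector field $E$, compactly supported in $\cU$, such that:
\begin{itemize}
\item[(a)] $\|v\|_{C^1}+\|E\|_{C^k}+\big\|\tfrac12|dv|^2+dv(Z+E)\big\|_{C^k}<\eps$;
\item[(b)] $Z'=Z+E+\nabla v$ is admissible, $h'\geq(1-\eps)h$ everywhere, and $\Delta'\geq(1-\eps)\Delta$ on $K$, where primes refer to $Z'$;
\item[(c)] the $\eps$-neighborhood of $x$ contains two segments on which the slopes of $v$ differ by more than $\Delta(x)/5$.
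\end{itemize}
\end{lemma}

\begin{proof}[Proof that Lemma \ref{step} implies Theorem \ref{local}]
Let $(K_k)$ be an exhaustion of $N^*$ by compact sets. Let $(x_k)$ be a sequence that visits each point of a countable dense subset of $N^*$ infinitely often. Start with $X_0=Z_0$ and $u_0=0$. At step $k\geq1$, apply the lemma to $Z_{k-1}$, $x_k$, $K_k$, $k$ and a number $\eps_k\leq2^{-k}$, and set
$$X_k=X_{k-1}+E_k,\qquad u_k=u_{k-1}+v_k,\qquad Z_k=X_k+\nabla u_k .$$
Then $Z_k$ is the admissible field given by (b). We write $\Delta_k$ for its function $\Delta$. The smooth functions $V_k=\frac12|du_k|^2+du_k(X_k)$ satisfy
$$V_k-V_{k-1}=\tfrac12|dv_k|^2+dv_k(Z_{k-1}+E_k)+du_{k-1}(E_k).$$
Since $u_{k-1}$ is smooth, we can choose $\eps_k$ so small that:
\begin{itemize}
\item $\|V_k-V_{k-1}\|_{C^k}\leq2^{-k}$;
\item $\partial_a^2u_{k-1}$ oscillates by less than $\Delta_{k-1}(x_k)/10$ on the $\eps_k$-neighborhood of $x_k$.
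\end{itemize}
By (c), the slopes of $u_k$ on two segments of this neighborhood then differ by more than $\Delta_{k-1}(x_k)/10$. This is a $C^1$ open condition. We choose all the later $\eps_j$ so small that it also holds for the limit.

Thus $X_k\to X$ and $V_k\to V$ in $C^\infty$, $u_k\to u$ in $C^1$, and \eqref{HJ} holds. By (b), the functions $\Delta_k$ are bounded below on each compact subset of $N^*$, uniformly in $k$. So, given $x\in N^*$, there is $c>0$ such that every neighborhood of $x$ contains two segments on which the slopes of $u$ differ by more than $c$. Hence $du$ is not strictly differentiable at any point of $N^*\times\{0\}$.

By Fathi's theorem the graph $\Gamma$ of $du$ is Lipschitz and invariant. The flow on $\Gamma$ projects to the flow of the Lipschitz field $Z=X+\nabla u$, which vanishes outside $\cU$. By (b) we have $d\tau(Z)\geq h_0\prod_{k\geq1}(1-2^{-k})$ on $\cU$, so each orbit in $\cU$ crosses $N\times\{0\}$ exactly once. The flow therefore defines a locally Lipschitz homeomorphism $N\times\R\to\cU$, and the orbits of $N^*\times\{0\}$ fill an open subset of $\cU$ of full measure. By invariance, $\Gamma$ is $C^1$ at no point above this set.
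\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
We first describe the computation behind the proof. Suppose that we tilt the zero section by $\kappa\,da^2$ at one point and follow the linearized flow. Then $1/R^+$ becomes $1/R^++\kappa$ and $1/R^-$ becomes $1/R^--\kappa$. Their sum $\Delta$ does not change, so a tilt of size comparable to $\Delta$, with a suitable sign, is available again at the next step.

\smallskip
{\it The tilt.} By (ii) we can choose $x_*\in\cL\times\T^{n-3}$ in the $\eps$-neighborhood of $x$, with $\sigma:=\Delta(x_*)/4>\Delta(x)/5$. Take coordinates $(a,y)$ centered at $x_*$, where $y\in\R^{n-2}$ consists of $b$ and of the torus coordinates. One of the numbers $1/R^\pm(x_*)$ is at least $2\sigma$. We assume that it is $1/R^-(x_*)$. In the other case, exchange $R^+$ and $R^-$ in the choices below and replace $w$ by $-w$.

Let $B$ be a closed ball centered at $y=0$, so small that $\sigma<1/R^-$ on $\{0\}\times B$. Enlarge $K$ so that it contains a neighborhood of $\{0\}\times B$. Choose $\eta>0$ with $\eta<1/R^+$ on $\{0\}\times B$. Let $\chi:B\to[0,1]$ be smooth, supported in the interior of $B$, with $\chi(0)=1$. Let $w$ be a smooth function supported in $[-1,1]$ such that
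$$w''(0)=\sigma,\qquad -\eta\leq w''\leq\sigma .$$
One can take for $w''$ an even function of zero mean, made of a narrow positive peak and two shallow negative bumps. The function $\kappa(s,y)=w''(s)\chi(y)$ satisfies
\begin{equation}\label{room}
-1/R^+(0,y)<\kappa(s,y)<1/R^-(0,y).
\end{equation}

Let $m>T_0\geq T$ be large integers. Let $\bar Z$ be obtained from $Z$ by replacing $Y^P$ with $Y^Q$ for $T_0\leq|\tau|\leq m+2$. This field is admissible. As $T_0\to\infty$, and uniformly in $m$, we have $\|\bar Z-Z\|_{C^k}\to0$ by the decay of $h_0$, and $\bar R^\pm\to R^\pm$ uniformly on $K$ by \eqref{tail}. We fix $T_0$ so large that, for all $m$:
\begin{itemize}
\item $\|\bar Z-Z\|_{C^k}<\eps/2$, and $|\bar\Delta-\Delta|\leq\eps\Delta/3$ on $K$;
\item \eqref{room} holds for $\bar R^\pm$, with a margin independent of $m$;
\item $\Phi_{\pm T_0}(\{0\}\times B)$ lies in the set $\{a=0,\ |b|<r/2\}$ of the chart of (iii).
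\end{itemize}
The last condition can be met by (ii), since $P$ and $Q$ preserve $\cL$. From now on only $m$ varies, and we put
$$\delta=\tfrac r2\,\mu^{-m-2}.$$

\smallskip
{\it Coordinates along the orbits.} Extend $a$ and $y$ to first integrals $\hat a$ and $y$ of $\bar Z$, and let $s=\hat a/\delta$. On the tube
$$|s|\leq2,\qquad y\in B,\qquad|\tau|\leq m+2,$$
we use the coordinates $(s,y,\tau)$, in which $\bar Z=h\,\partial_\tau$. The notation $O(\cdot)$ will refer to bounds that are uniform in $m$ and that hold for each derivative, with a constant depending on its order. Let $\alpha(y,\tau)$ be the value of $|d\hat a|^2/h$ at $s=0$. We claim that $\alpha=O(\mu^{-|\tau|}e)$, and that for any functions $U,U'$ on the tube,
\begin{equation}\label{metric}
\frac{\delta^2}{h}\langle dU,dU'\rangle=\alpha\,U_sU'_s+\cB(dU,dU'),
\end{equation}
where the coefficients of the bilinear form $\cB$ in the basis $ds,dy,d\tau$ are $O(\delta e)$.

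For $|\tau|\leq T_0$ this is clear, since $(\hat a,y,\tau)$ are fixed smooth coordinates and $\hat a=\delta s$. Consider $T_0\leq\tau\leq m+2$; negative times are treated in the same way. Up to the sign of the chart at $q$, we have $\Phi_{T_0}(a,y)=(\mu^{T_0}a,y'(a,y))$, for a smooth map $y'$ that does not depend on $m$. Put
$$\xi=\mu^\tau\hat a=\delta\mu^\tau s,\qquad y'=y'(\delta s,y).$$
We have $|\xi|\leq r$ on the tube. By (iii), the point with coordinates $(\xi,y',\tau)$ is
$$\big(G_\theta(\mu^{-\theta}\xi,y'),\tau\big),$$
where $\theta$ is the fractional part of $\tau$ and $G_\theta$ is the isotopy generated by $Y^Q$. The first component is smooth and $1$-periodic in $\tau$. Hence, in the coordinates $(\xi,y',\tau)$, the coefficients of the dual metric divided by $h=h_0$ are $O(\exp(2\sqrt\tau))=O(\mu^\tau e)$. Now
$$d\hat a=\mu^{-\tau}(d\xi-\xi\ln\mu\,d\tau),$$
and $dy$ has coefficients $O(1)$ in these coordinates. So for $\omega,\omega'$ among the $dy_i$ and $d\tau$,
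$$\frac{|d\hat a|^2}h=O(\mu^{-\tau}e),\qquad\frac{\langle d\hat a,\omega\rangle}h=O(e),\qquad\frac{\langle\omega,\omega'\rangle}h=O(\mu^\tau e)=O(e/\delta).$$
Each derivative in $s$ gains a factor $\delta\mu^\tau$, so $|d\hat a|^2/h=\alpha+O(\delta e)$. Since $\delta\,ds=d\hat a$, the claim follows.

The same formulas show that the tube has regained a definite size at its two ends. Namely, for $m\leq|\tau|\leq m+2$, the change of variables between $(s,y,\tau)$ and $N\times\R$ is $O(1)$, and so is its inverse.

\smallskip
{\it Propagating the tilt.} By \eqref{metric},
\begin{equation}\label{scaled}
\tfrac12|d(\delta^2U)|^2+d(\delta^2U)(\bar Z)=h\delta^2\Big(U_\tau+\tfrac12\alpha U_s^2+\tfrac12\cB(dU,dU)\Big).
\end{equation}
We look for $U$ that makes the right hand side vanish, with $U(s,y,0)=w(s)\chi(y)$. For $(U_s,U_y)$ in any fixed ball and $m$ large, the implicit function theorem puts this equation in the form
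$$U_\tau+\cH(s,y,\tau,U_s,U_y)=0,\qquad \cH=\tfrac12\alpha(y,\tau)p_s^2+O(\delta e).$$
The function $\cH$ and its first derivatives vanish on $\{p_s=p_y=0\}$.

Let $\varrho(y,\tau)=\int_0^\tau\alpha(y,t)\,dt$. The characteristics of $\frac12\alpha p_s^2$ issued from the graph of $d(w\chi)$ have bounded momenta, and they project to
$$\pi^0_\tau(s,y)=\big(s+\varrho(y,\tau)w'(s)\chi(y),\,y\big).$$
Since $-\bar R^-(0,y)\leq\varrho\leq\bar R^+(0,y)$, the Jacobian $1+\varrho\kappa$ is bounded below by a positive constant, by \eqref{room}. So the $\pi_\tau^0$ are diffeomorphisms of $[-2,2]\times B$, and they are $O(1)$ together with their inverses.

As $e$ is integrable, Gronwall's inequality, applied to Hamilton's equations and to their variational equations, shows that the characteristics of $\cH$ differ from the previous ones by $O(\delta)$ for $|\tau|\leq m+2$. Their projections are thus $C^1$ close to $\pi^0_\tau$. They are the identity outside $[-1,1]\times{\rm supp}\,\chi$, where the momenta remain zero. Hence they are diffeomorphisms for large $m$. The method of characteristics then gives a solution $U=O(1)$ on the tube, supported in $[-1,1]\times{\rm supp}\,\chi$ for every $\tau$.

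Fix a smooth $\zeta:\R\to[0,1]$ that equals $1$ near $(-\infty,0]$ and $0$ near $[1,\infty)$. Define
$$v=\delta^2\,\zeta(|\tau|-m)\,U,$$
extended by zero outside the tube. By \eqref{metric}, $\|v\|_{C^1}\to0$ as $m\to\infty$. By \eqref{scaled}, the function $\frac12|dv|^2+dv(\bar Z)$ is supported in $m\leq|\tau|\leq m+1$ and is $O(\delta^2)$ there. Since the tube has a definite size in this region, the $C^k(M)$ norm of this function is at most $\delta^2$ times a polynomial in $m$, and so it tends to $0$.

On the slice $\tau=0$ we have $v=\delta^2w(a/\delta)\chi(y)$. The slope of $v$ is $0$ on the segment $\{|a|\leq\delta,\ y=0\}$, and it is close to $\sigma$ on very short segments centered at $x_*$. This gives (c).

\smallskip
{\it Restoring the holonomy.} By \eqref{metric}, $d\tau(\nabla v)=h\,O(\delta)$. Let $\pi_\tau$ be the holonomy of $\bar Z+\nabla v$ in the coordinates $(s,y)$. For $|\tau|\leq m$, the orbits of this field are the projected characteristics. For $m\leq|\tau|\leq m+1$, both $\alpha$ and $\nabla v/h$ are $O(\delta)$. Therefore
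\begin{equation}\label{holo}
\pi_\tau=\pi_\tau^0+O(\delta)\qquad\text{for }|\tau|\leq m+1 .
\end{equation}
For $m+1\leq\pm\tau\leq m+2$ we redefine
$$\pi_\tau=\id+\zeta(|\tau|-m-1)\,(\pi_{\pm(m+1)}-\id).$$
By \eqref{holo} and \eqref{room} these are again diffeomorphisms, and they are $O(1)$ together with their inverses. Let $E_1=h_0\,(\partial_\tau\pi_\tau)\circ\pi_\tau^{-1}$ on these two pieces of the tube, and $E_1=0$ elsewhere. This is a smooth field tangent to the slices, and its support is disjoint from that of $v$. Its $C^k(M)$ norm is at most $h_0(m)$ times a polynomial in $m$, and so it tends to $0$.

Set $E=\bar Z-Z+E_1$. Then (a) holds for large $m$, and so does $h'\geq(1-\eps)h$. The holonomy of $Z'=\bar Z+E_1+\nabla v$ in the tube is $\pi_\tau$, and $\pi_{\pm(m+2)}=\id$. Hence $Z'$ and $\bar Z$ have exactly the same holonomy at the times $\pm(m+2)$, and $Z'$ is admissible.

\smallskip
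{\it The new value of $\Delta$.} Orbits that start outside the tube are those of $\bar Z$, and there $\Delta'=\bar\Delta$. Inside the tube, the first integral of $Z'$ that extends $a$ is $\delta S$, where $S=s\circ\pi_\tau^{-1}=O(1)$. By \eqref{metric},
$$|d(\delta S)|^2/h'=\alpha S_s^2+O(\delta e).$$
Consider the orbit that starts at $(s,y)$, and write $\kappa=\kappa(s,y)$. By \eqref{holo}, for $|\tau|\leq m$ its $y$ coordinate stays within $O(\delta)$ of $y$, and $S_s=(1+\varrho\kappa)^{-1}+O(\delta)$ along it. The times $m\leq|\tau|\leq m+2$ contribute at most $C\delta$ to $R'^\pm$ and to $\bar R^\pm$. By \eqref{tail}, so do the later times. Since $\partial_\tau\varrho=\alpha$, we obtain, with $\bar R^\pm=\bar R^\pm(0,y)$ and up to errors bounded by $C\delta$,
$$R'^+=\int_0^{\bar R^+}\frac{d\varrho}{(1+\varrho\kappa)^2}=\frac{\bar R^+}{1+\kappa\bar R^+},\qquad
R'^-=\int_{-\bar R^-}^0\frac{d\varrho}{(1+\varrho\kappa)^2}=\frac{\bar R^-}{1-\kappa\bar R^-}.$$
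These quantities are bounded away from $0$ and $\infty$. Taking inverses and adding, we find
$$|\Delta'(\delta s,y)-\bar\Delta(0,y)|\leq C\delta .$$
Finally, $\Delta$ is continuous and positive, and $|\bar\Delta-\Delta|\leq\eps\Delta/3$ on $K$. Hence $\Delta'\geq(1-\eps)\Delta$ on $K$ for large $m$, which completes the proof of (b).
\end{proof}

It remains to construct the two maps. We use the classical description of Plykin's example as the quotient of a derived from Anosov diffeomorphism; see \cite[Chapter 17]{KH}.

\begin{lemma}
There exists a stretching pair.
\end{lemma}

\begin{proof}
The automorphism $A=\left(\begin{smallmatrix}13&8\\8&5\end{smallmatrix}\right)$ of $\T^2$ fixes the four half-integer points and the points $\pm q$, where $q=(1/4,0)$. Let $(a,b)$ be orthonormal linear coordinates in which $A(a,b)=(\mu a,b/\mu)$, with $\mu=9+4\sqrt5$. Let $\beta$ be a smooth even function on $\R^2$, equal to $1$ near $0$ and supported in the ball of small radius $r_1$.

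Using coordinates centered at each of these fixed points, let $L_0$ be the time one map of $2\ln\mu\;\beta\,b\,\partial_b$ around the four half-integer points. Let $L_1$ be the time one map of $\ln\mu\;\beta\,b\,\partial_b$ around $\pm q$. Both are extended by the identity. The diffeomorphisms
$$\tilde P=A\circ L_0,\qquad\tilde Q=A\circ L_0\circ L_1$$
commute with $-\id$ and multiply $da$ by $\mu$. Near the half-integer points, both are equal to $(a,b)\mapsto(\mu a,\mu b)$. Near $q$ we have $\tilde Q(a,b)=(\mu a,b)$.

The quotient $\T^2/\pm\id$ is a smooth sphere, with the chart $(a+ib)^2$ at each of the four branch points. Let $S^*$ be the complement of these points. In these four charts, the quotient maps $P$ and $Q$ are the multiplication by $\mu^2$. So $P$ and $Q$ are orientation preserving diffeomorphisms of $S^2$, and they are isotopic to the identity by \cite{smale}. Both send the complement of four small round discs around the branch points into itself. This proves (i) and (iii).

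The line $\{q+(0,b):b\in\R\}$ is dense in $\T^2$. It contains no half-integer point, since $q$ is the only fixed point of $A$ on it. The map $L_0$ moves points along this line by at most $2r_1$. Hence $\tilde P$ acts on it by a map $b\mapsto b'$ with $|b'|\leq(|b|+2r_1)/\mu$, and every compact arc is eventually mapped into $\{|b|\leq r_1\}$. If $r_1$ is small, this last arc does not meet the support of $L_0$, and $b'=b/\mu$ on it. This proves (ii).
\end{proof}

\end{document}
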